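\documentclass[11pt, reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\tP}{\tilde{P}}
\newcommand{\Db}{\mathrm{D^b}}
\newcommand{\Dqc}{\mathrm{D_{qc}}}
\newcommand{\tf}{\mathrm{tf}}
\DeclareMathOperator{\Pic}{Pic}
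\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Halphen surfaces and the birational Torelli problem]{Halphen surfaces and the birational Torelli problem for Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n \geq 3$ we construct at least $2^{2^{n-3}}$ pairwise non-birational, simply connected Calabi--Yau $n$-folds which are deformation equivalent, derived equivalent, and have Hodge isometric integral middle cohomology. Thus the birational Torelli problem has a negative answer in every dimension $n \geq 3$, and the ambiguity grows at least doubly exponentially with $n$. We also prove that the ambiguity is always finite: within a deformation class of Calabi--Yau manifolds, either the Hodge structure or the derived category determines the birational type up to finitely many possibilities.
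\end{abstract}

\maketitle

\section{Introduction}

We work over $\bC$. A \emph{Calabi--Yau manifold} is a smooth projective variety $X$ of dimension $n \geq 3$ with $\omega_X \cong \cO_X$ and $\rH^j(X,\cO_X)=0$ for $0<j<n$.

Let $r_0, r_1, r_2, \ldots = 2,3,7,43,\ldots$ be Sylvester's sequence, defined by $r_{i+1}=r_0\cdots r_i+1$. Fix $n \geq 3$ and set
\[
d=n-2, \qquad M=r_0 \cdots r_d, \qquad N=M-1, \qquad a_i=M/r_i .
\]
Then $a_0+\dots+a_d=N$. Let $S$ be a smooth projective rational surface, and let $\sigma$ be a section of $\omega_S^{-M}$ with smooth nonempty zero divisor. In the total space of $\bigoplus_i \omega_S^{-a_i}$, consider the hypersurface
\begin{equation}\label{X}
y_0^{r_0}+y_1^{r_1}+\dots+y_d^{r_d}+\sigma=0 .
\end{equation}
It compactifies to a simply connected Calabi--Yau $n$-fold $X(S,\sigma)$ (Proposition~\ref{prop-CY}).

Such a section exists when $S$ is a \emph{Halphen surface of index $N$}, by which we mean a relatively minimal rational genus one fibration with a multiple fiber $NF$, where $F$ is smooth. Indeed $-K_S \sim F$, and we can take $\sigma$ to vanish on $F$ and on one ordinary smooth fiber. Applying this to the Fourier--Mukai partners of a Halphen surface gives our main result, in which $\varphi$ is Euler's function.

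\begin{theorem}\label{theorem-main}
For every $n \geq 3$ there are $\varphi(N)/2$ simply connected Calabi--Yau $n$-folds such that any two of them, $X$ and $Y$, have the following properties:
\begin{enumerate}
\item $X$ and $Y$ are deformation equivalent.
\item There is an equivalence $\Db(X) \simeq \Db(Y)$.
\item There is a Hodge isometry $\rH^n(X,\bZ)_{\tf} \cong \rH^n(Y,\bZ)_{\tf}$.
\item $X$ and $Y$ are not birational.
\end{enumerate}
\end{theorem}

For $n=3,4,5$ we have $N=5,41,1805$, so the theorem gives $2$, $20$, and $684$ manifolds. For $n \geq 5$, the inequalities $\varphi(N) \geq \sqrt{N}$ and $M \geq 6^{2^{n-3}}$ give $\varphi(N)/2 \geq 2^{2^{n-3}}$.

The abundance of Fourier--Mukai partners persists under deformation.

\begin{corollary}\label{corollary-general}
A very general small deformation of any of these manifolds has at least $\varphi(N)/2$ pairwise non-birational Fourier--Mukai partners in its deformation class.
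\end{corollary}

\subsection{The birational Torelli problem}
The problem asks whether conditions (1) and (3) force two Calabi--Yau manifolds to be birational. Borisov, C\u{a}ld\u{a}raru, and Perry~\cite{BCP}, and independently Ottem and Rennemo~\cite{OR}, found a counterexample for $n=3$ among intersections of two Grassmannians in $\bP^9$. Manivel~\cite{Manivel} found one for $n=5$, and Rampazzo~\cite{Rampazzo} for $n=m^2-1$ with $m$ even. These examples come from dualities of homogeneous varieties. They occur in pairs, and in odd dimensions. Theorem~\ref{theorem-main} answers the problem in all dimensions. To our knowledge, it also gives the first proof that the number of non-birational Fourier--Mukai partners of a Calabi--Yau manifold, in the above sense, can be arbitrarily large. The analogous fact for K3 surfaces is due to Oguiso~\cite{Oguiso}.

Our second result says that the Torelli principle does hold up to finite ambiguity.

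\begin{theorem}\label{theorem-finite}
Let $X$ be a Calabi--Yau $n$-fold. Consider the Calabi--Yau manifolds $Y$ deformation equivalent to $X$ for which there is either a Hodge isometry $\rH^n(X,\bZ)_{\tf} \cong \rH^n(Y,\bZ)_{\tf}$ or an equivalence $\Db(X) \simeq \Db(Y)$. These fall into finitely many birational equivalence classes.
\end{theorem}

Szendr\H{o}i~\cite{Szendroi} proved finiteness for threefolds with a given period point and a polarization of bounded degree. Theorem~\ref{theorem-finite} assumes no bound on a polarization. We deduce it from general results on the minimal model program, boundedness, and Hodge loci. We do not know whether the hypothesis of deformation equivalence can be removed, and we do not claim that the numbers in Theorem~\ref{theorem-main} are optimal.

\subsection{Fiber products over a weighted line}
C\u{a}ld\u{a}raru~\cite{Caldararu} proposed genus one fibrations as a source of counterexamples to Torelli. The construction closest to ours is due to Uehara. He showed that Halphen surfaces can have many Fourier--Mukai partners~\cite{Uehara1}, and took fiber products over $\bP^1$, in the manner of Schoen~\cite{Schoen}, to obtain counterexamples to birational Torelli among threefolds of Kodaira dimension one~\cite{Uehara2}. The Kodaira dimension there is positive because of the multiple fiber.

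To obtain a trivial canonical bundle, we take the fiber product over the stack $\cP=\bP(1,N)$, over which $S$ has no multiple fibers. The second factor must then be a suitable family over $\cP$ with smooth total space. The equation~\eqref{X} supplies one, with $N$ doubly exponential in the dimension. The use of Sylvester's sequence to build extreme Calabi--Yau varieties follows Esser, Totaro, and Wang~\cite{ETW}, and the crepant resolution we need is due to Singh~\cite{Singh}.

We prove non-birationality without classifying minimal models. Instead we determine the rigid prime divisors, and recover the genus one fibration from them.

\subsection{Organization of the paper}
In \S\ref{section-geometry} we construct $X(S,\sigma)$ and describe it as a fiber product. In \S\ref{section-partners} we define the manifolds of Theorem~\ref{theorem-main} and prove parts (1) and (2). Part (3) is proved in \S\ref{section-hodge}. In \S\ref{section-main} we prove part (4) and Corollary~\ref{corollary-general}. Theorem~\ref{theorem-finite} is proved in \S\ref{section-finite}, independently of the rest. Appendix~\ref{appendix} recalls the toric resolution.

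\subsection{Notation}
The subscript $\tf$ denotes the quotient by torsion. A Hodge isometry is an isomorphism of Hodge structures preserving the cup product pairing. Deformation equivalence is the equivalence relation generated by smooth projective families over connected varieties. A prime divisor $D$ is \emph{rigid} if $h^0(\cO(D))=1$. We write $\disc L$ for the discriminant group of a lattice $L$, with its quadratic form if $L$ is even. Note that $N$ is odd.

\section{Geometry of the hypersurfaces}\label{section-geometry}

\subsection{A toric pencil}
Let $\Delta \subset \mathbf{R}^{d+1}$ be the simplex with vertices $0, r_0e_0,\dots,r_de_d$. Its toric variety is $P=\bP(a_0,\dots,a_d,1)$, which contains $\bA^{d+1}$ with coordinates $y_0,\dots,y_d$. Since $\sum a_i=M-1$, the point $(1,\dots,1)$ has lattice distance one from every facet of $\Delta$. Hence $P$ is Gorenstein, and its anticanonical sections are the polynomials with exponents in $\Delta$, multiplied by $\partial_{y_0}\wedge\dots\wedge\partial_{y_d}$.

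\begin{lemma}[{\cite[\S4]{Singh}}]\label{lemma-resolution}
There is a projective toric crepant resolution $\tP \to P$ which is an isomorphism over $\bA^{d+1}$.
\end{lemma}

Let $U \subset \tP \times \bA^1$ be the family of anticanonical divisors
\[
y_0^{r_0}+\dots+y_d^{r_d}+z=0 .
\]
Write $U_z$ for its fibers, and put $W=U_1$. The group $\Gm$ acts on $\tP$ with weight $a_i$ on $y_i$, and on $U$ with weight $M$ on $z$.

\begin{lemma}\label{lemma-U}
The following hold:
\begin{enumerate}
\item $U$ is smooth and irreducible, and flat over $\bA^1$. The fibers $U_z$ with $z \neq 0$ are smooth, connected, and isomorphic to $W$.
\item There is a $\Gm$-fixed point $w \in \tP$ contained in every $U_z$.
\item The classes of $U$ and $U_0$ in the Grothendieck ring of varieties are polynomials in $[\bA^1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The vertex monomials $1, y_0^{r_0},\dots,y_d^{r_d}$ generate $\omega_{\tP}^{-1}$ and define a generically finite map to $\bP^{d+1}$. By Bertini's theorem, a general hypersurface $\sum c_iy_i^{r_i}+c=0$ in $\tP$ is smooth and connected, and a general hypersurface $\sum c_iy_i^{r_i}+c+c'z=0$ in $\tP\times\bA^1$ is smooth. The torus action and an affine change of $z$ identify these with $U_z$ for $z \neq 0$ and with $U$. All fibers have dimension $d$, so (1) follows.

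The group $\Gm$ acts trivially on the open orbit of the divisor at infinity of $P$. On this orbit the equation is $\sum y_i^{r_i}=0$, independently of $z$. It has at least two terms, and so has a solution. This proves (2).

For (3), let $O \subset \tP$ be a torus orbit lying over the orbit of $P$ attached to a face $\Gamma \subset \Delta$. Put $I=\{i \mid r_ie_i \in \Gamma\}$. Then $U_0 \cap O$ is defined by $\sum_{i\in I}y_i^{r_i}=0$. As the $r_i$ are pairwise coprime, the differences $r_ie_i-r_je_j$ with $i,j \in I$ generate the saturated sublattice $\{m \in \bZ^I \mid \sum m_i/r_i=0\}$. Hence $U_0\cap O$ is empty, or all of $O$, or the product of a torus with a hypersurface $\{1+u_1+\dots+u_j=0\} \subset \Gm^j$. In each case its class is a polynomial in $[\bA^1]$. Finally, $U \cap (O\times\bA^1)$ is isomorphic to $O$ if $0 \in \Gamma$, and to $(U_0\cap O)\times\bA^1$ otherwise.
\end{proof}

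\subsection{The Calabi--Yau manifolds}
Let $(S,\sigma)$ be as in the introduction. Let $\hat S \to S$ be the $\Gm$-torsor whose functions of weight $j$ are the sections of $\omega_S^{-j}$, so that $\sigma$ is a function on $\hat S$ of weight $M$. Define
\[
X(S,\sigma)=(\hat S\times_{\bA^1}U)/\Gm \ \subset \ \tP_S=(\hat S \times \tP)/\Gm ,
\]
and let $p \colon X(S,\sigma) \to S$ be the projection, which is flat. Rescaling $\sigma$ does not change $X(S,\sigma)$ up to isomorphism.

\begin{proposition}\label{prop-CY}
$X=X(S,\sigma)$ is a simply connected Calabi--Yau $n$-fold.
\end{proposition}

\begin{proof}
Locally on $S$, the scheme $X$ is the fiber product of $\sigma \colon S \to \bA^1$ and $U \to \bA^1$. The first map is smooth over $0$ and the second is smooth away from $0$, so $X$ is smooth.

The expression $(\sum y_i^{r_i}+\sigma)\,\partial_{y_0}\wedge\dots\wedge\partial_{y_d}$ has weight $M-N=1$. It is therefore a section of $\omega_{\tP_S/S}^{-1}\otimes\omega_S^{-1}$, and $X$ is an anticanonical divisor in the smooth projective rational variety $\tP_S$. Adjunction and the sequence $0 \to \omega_{\tP_S} \to \cO_{\tP_S} \to \cO_X \to 0$ show that $X$ is a connected Calabi--Yau manifold.

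Over $\{\sigma \neq 0\}$ the map $p$ is a topological fibration with fiber $W$, and the point $w$ gives a section over all of $S$. Since $S$ is simply connected, $\pi_1(X)$ is generated by the image of $\pi_1(W)$, and hence by that of $\pi_1(W\cap\bA^{d+1})$. Over a small disc transverse to $\{\sigma=0\}$, the hypersurface~\eqref{X} is $\{y \mid |\sum y_i^{r_i}|<\varepsilon\}$. This set contains a copy of $W \cap \bA^{d+1}$ as a fiber, and weighted scaling contracts it to a point. So $\pi_1(X)=1$.
\end{proof}

\subsection{The fiber product description}
Let $B=\bA^2\setminus\{0\}$, with coordinates $s,t$ of weights $1,N$. The map $st \colon B \to \bA^1$ is smooth. Set
\[
\cP=[B/\Gm], \qquad \cW=[(B\times_{\bA^1}U)/\Gm].
\]
Then $\cW$ is a smooth proper Deligne--Mumford stack of dimension $n-1$, whose stabilizers have order dividing $N$. The projection $g\colon\cW \to \cP$ is flat and projective. The open substack $\{s \neq 0\}$ of $\cW$ is $U$, which is rational.

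\begin{lemma}\label{lemma-tate}
The Hodge structure $\rH^*(\cW,\bQ)$ consists of classes of type $(j,j)$.
\end{lemma}

\begin{proof}
The complement of $U$ in $\cW$ is $[U_0/\mu_N]$. The group $\mu_N$ acts trivially on the cohomology of $U_0$, since it acts through $\Gm$. By Lemma~\ref{lemma-U}(3), the Hodge--Deligne polynomial of $\cW$ has only diagonal terms. The cohomology of $\cW$ is pure, so this polynomial determines its Hodge numbers.
\end{proof}

Now let $S \to \bP^1$ be a Halphen surface of index $N$, with multiple fiber $NF$ over $\infty$ and a smooth fiber over $0$. Assume all of its fibers are irreducible. Recall from \cite[\S2]{CD12} that $-K_S \sim F$ and that $\cO_F(F)$ has order exactly $N$. The anticanonical ring is $\bC[s,t]$, where $s$ has degree $1$ and cuts out $F$, and $t$ has degree $N$ and cuts out the fiber over $0$. These sections define a flat morphism $f \colon S \to \cP$, and from the definitions
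\begin{equation}\label{fiber-product}
X(S,st)=S\times_{\cP}\cW .
\end{equation}
The geometric fiber of $f$ over the stacky point is the \'etale cover of $F$ defined by $\cO_F(F)$, which is connected. So the projection
\[
q \colon X(S,st) \to \cW
\]
is flat with geometrically integral fibers. In particular, every prime divisor which does not dominate $\cW$ is the pullback of a prime divisor on $\cW$.

\section{The Fourier--Mukai partners}\label{section-partners}

\subsection{Construction}\label{subsection-construction}
Fix a rational elliptic surface $J \to \bP^1$ with a section and twelve nodal fibers. Choose points $0,\infty \in \bP^1$ with smooth fibers $J_0,J_\infty$ such that:
\begin{enumerate}
\item[(a)] no nontrivial automorphism of $\bP^1$ fixes $\infty$ and preserves the set of twelve critical values;
\item[(b)] there is no dominant rational map to $J_\infty$ from $J_0$, from $W$, or from a rigid prime divisor of $\cW$.
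\end{enumerate}
Once $0$ is chosen, (a) excludes finitely many choices of $\infty$ and (b) excludes countably many. Indeed, $\Pic(\cW)$ is countable, a given variety dominates only countably many elliptic curves up to isomorphism, and $J$ is not isotrivial.

Let $K=\bC(\bP^1)$. By Ogg--Shafarevich theory \cite[Chapter V]{CD89}, the group $\rH^1(K,J_K)$ is the direct sum of the corresponding local groups, and the local group at a smooth fiber is $(\bQ/\bZ)^2$. Let $\xi$ be an element of order $N$ supported at $\infty$. For $k \in (\bZ/N)^\times$, let $S_k \to \bP^1$ be the relatively minimal model of the torsor $k\xi$. It is a Halphen surface of index $N$. Its reduced multiple fiber $F_k$ is isogenous to $J_\infty$, and its other fibers are those of $J$. We set
\[
X_k=S_k\times_{\cP}\cW
\]
as in~\eqref{fiber-product}. The manifolds of Theorem~\ref{theorem-main} are the $X_k$ for $k \in (\bZ/N)^\times/\pm1$.

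\subsection{Deformation equivalence}

\begin{proposition}\label{prop-deformation}
The $X_k$ are fibers of a smooth projective family over an irreducible variety.
\end{proposition}

\begin{proof}
Since $-K_{S_k}$ is nef and the fibers are irreducible, all negative curves on $S_k$ are $(-1)$-curves. So $S_k$ is the blowup of $\bP^2$ at nine distinct points $x_i$ of a smooth cubic $C$, and $\ell=\cO_C(3)(-\sum x_i)$ has order $N$. Conversely, any such data define a Halphen surface of index $N$ \cite[\S2]{CD12}.

The pairs $(C,\ell)$ with $\ell$ of order $N$ form a finite \'etale cover of the space of smooth cubics. This cover is connected, because the monodromy group $\mathrm{SL}_2(\bZ)$ is transitive on elements of order $N$ in $(\bZ/N)^2$. The point $x_9$ is determined by $\ell$ and $x_1,\dots,x_8$, so the data $(C,x_1,\dots,x_9)$ form an irreducible variety. On each of the corresponding surfaces $h^0(\omega^{-M})=2$. Hence the choices of $\sigma$ with smooth zero divisor form an open subset of a vector bundle over this variety. The construction of $X(S,\sigma)$ over this open subset gives the required family.
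\end{proof}

\subsection{Derived equivalence}

\begin{proposition}\label{prop-derived}
There is an equivalence $\Db(X_k) \simeq \Db(X_1)$.
\end{proposition}

\begin{proof}
Write $S=S_1$. The surface $S_k$ is the relative moduli space of stable sheaves of rank one and degree $k$ on the fibers of $S$. As $k$ is prime to the multisection index $N$, there is a universal sheaf $\cK$ on $S\times S_k$, supported on $S\times_{\bP^1}S_k$, and it is the kernel of an equivalence \cite{Bridgeland}, \cite[\S4]{BM}. We first lift $\cK$ to the fiber product over $\cP$.

Equivalences commute with Serre functors, so there is an isomorphism
\[
\theta\colon\cK\otimes\mathrm{pr}_1^*\omega_S^{-1}\cong\cK\otimes\mathrm{pr}_2^*\omega_{S_k}^{-1}.
\]
It makes $\cK$ a module over $\bigoplus_{j\in\bZ}(\mathrm{pr}_1^*\omega_S^{-1}\otimes\mathrm{pr}_2^*\omega_{S_k})^j$. Thus $\cK$ is the pushforward of a sheaf $\cK'$ on the $\Gm$-torsor $(\hat S\times\hat S_k)/\Gm$ over $S\times S_k$.

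Convolution with $\cK$ is an equivalence $\Db(S\times S)\simeq\Db(S\times S_k)$. Applying it to line bundles on the diagonal shows that multiplication gives an isomorphism
\[
\rH^0(S,\omega_S^{-j}) \cong \Hom(\cK,\cK\otimes\mathrm{pr}_1^*\omega_S^{-j}).
\]
The same holds for $S_k$. Hence $\theta$ identifies the two anticanonical rings so that corresponding elements act in the same way on $\cK'$. Let $s_k,t_k$ correspond to $s,t$. Since $\cK$ is supported on the fiber product over $\bP^1$, the section $t_k$ cuts out the fiber over $0$, and we may use $(s_k,t_k)$ to define $S_k \to \cP$. The sheaf $\cK'$ is annihilated by $s-s_k$ and $t-t_k$, which are the equations of $S\times_{\cP}S_k$.

It follows that the equivalence $\Dqc(S_k)\simeq\Dqc(S)$ is linear over $\Dqc(\cP)$. All the stacks involved are quotients of quasi-projective varieties by $\Gm$, and so are perfect in the sense of~\cite{BFN}. As $\cW$ is flat over $\cP$, \cite[Theorem 1.2]{BFN} gives
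\[
\Dqc(X_k)\simeq\Dqc(S_k)\otimes_{\Dqc(\cP)}\Dqc(\cW)\simeq\Dqc(S)\otimes_{\Dqc(\cP)}\Dqc(\cW)\simeq\Dqc(X_1).
\]
Now pass to compact objects.
\end{proof}

\section{The Hodge structures}\label{section-hodge}

In dimension greater than three a derived equivalence does not directly give an isometry of integral cohomology, so we construct one. Put $\Lambda_k=\rH^n(X_k,\bZ)_{\tf}$. Let $A_k\subset\Lambda_k$ be the sublattice of Hodge classes, which is zero for odd $n$, and let $H_k=A_k^\perp$. Then $H_k\otimes\bQ$ is the sum of the irreducible sub-Hodge structures which are not of Tate type. Morphisms of Hodge structures therefore respect the sublattices $H_k$.

\subsection{Relative correspondences}
Let $Y=X_k\times_{\cW}X_l$. This is an integral scheme of dimension $n+1$, finite over $X_k\times X_l$ and birational to its image. A \emph{relative correspondence} is an $n$-cycle on $X_k\times X_l$ supported on this image. Over the generic point of $\cW$ it restricts to a divisor on a product of two genus one curves, and so induces a homomorphism of their Jacobians.

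\begin{lemma}\label{lemma-degenerate}
If a relative correspondence $Z$ induces zero on Jacobians, then $Z_*H_k=0$.
\end{lemma}

\begin{proof}
After multiplying $Z$ by a positive integer, we may lift it to $Y$ and assume that on the generic fiber it is linearly equivalent to a sum of pullbacks from the two curves. The fibers of $Y\to\cW$ are geometrically integral, so vertical prime divisors are pulled back from $\cW$. Hence $Z$ is rationally equivalent on $Y$ to $\mathrm{pr}_1^*D+\mathrm{pr}_2^*D'$, for divisors $D$ on $X_k$ and $D'$ on $X_l$. Writing $q$ and $q'$ for the maps to $\cW$, we get
\[
Z_*x=q'^*q_*(D\cdot x)+D'\cdot q'^*q_*x .
\]
Both terms factor through $\rH^*(\cW,\bQ)$, so they vanish on $H_k$ by Lemma~\ref{lemma-tate}.
\end{proof}

\begin{lemma}\label{lemma-H}
There is a Hodge isometry $H_1\cong H_k$.
\end{lemma}

\begin{proof}
On the generic fiber over $\bP^1$, the sheaf $\cK$ is a Poincar\'e line bundle, and so induces an isomorphism of Jacobians. Represent it by a divisor whose components are finite over both curves. Extend scalars to $\bC(\cW)$, and let $\Theta$ be the closure in $X_1\times X_k$.

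The composition $\Theta^t\circ\Theta$, computed by refined intersection, is represented by a relative correspondence. Over the generic point of $\cW$ it is the usual composition of finite correspondences of curves. The transpose induces the dual homomorphism, and the dual of an isomorphism of elliptic curves is its inverse. By Lemma~\ref{lemma-degenerate}, applied to the difference of $\Theta^t\circ\Theta$ and the diagonal, $\Theta^t_*\Theta_*$ is the identity on $H_1$. Likewise $\Theta_*\Theta^t_*$ is the identity on $H_k$. The maps $\Theta_*$ and $\Theta^t_*$ are integral and adjoint, so $\Theta_*$ is an isometry.
\end{proof}

\subsection{The Hodge classes}
In this subsection $n=2m$ is even.

\begin{lemma}\label{lemma-A}
The following hold:
\begin{enumerate}
\item $A_k$ is indefinite, and $\disc A_k$ is generated by at most $\rk A_k-10$ elements.
\item $H_k$ is even, and for every $x\in\Lambda_k$ there is $x'\in A_k$ with $x'^2\equiv x^2 \bmod 2$.
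\end{enumerate}
\end{lemma}

\begin{proof}
The edge of $\Delta$ from $2e_0$ to $3e_1$ has lattice length one. So $\tP$ contains an invariant curve of anticanonical degree one. This curve is the intersection of $d=2m-2$ invariant divisors, each of which defines a divisor class on $X_k$. Let $\beta$ be the product of half of these classes, and $\beta'$ the product of the other half. Then $\beta\beta'$ has degree one on a fiber of $p$, so
\[
(p^*\alpha\cdot\beta)\cdot(p^*\alpha'\cdot\beta')=\alpha\cdot\alpha' \qquad \text{for } \alpha,\alpha'\in\rH^2(S_k,\bZ).
\]
The lattice $\rH^2(S_k,\bZ)$ is algebraic and unimodular of rank $10$. Hence the form on $A_k$ has rank at least $10$ modulo every prime, which gives the bound on generators. The class $p^*[F_k]\cdot\beta$ is nonzero and isotropic, so the nondegenerate lattice $A_k$ is indefinite.

For (2) we use cohomology with coefficients in $\bZ_{(2)}$. With these coefficients $\cW$ satisfies Poincar\'e duality, since $N$ is odd. By~\eqref{fiber-product}, the tangent bundle of $X_k$ has class $p^*T_{S_k}+q^*(T_{\cW}-g^*T_{\cP})$ in K-theory. The class $c_1(S_k)$ is pulled back from $\cP$, and $c_2(S_k)=12$ is even. So modulo $2$ all Chern classes of $X_k$ are pulled back from $\cW$. By Wu's formula there is then a class $c\in\rH^n(\cW,\bZ_{(2)})$ with
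\[
x^2\equiv q^*c\cdot x=c\cdot q_*x \mod 2 \qquad\text{for all } x \in \Lambda_k.
\]
Since $q^*c$ is a Hodge class, $H_k$ is even. Let $\eta$ be the pullback of the class of a $(-1)$-curve on $S_k$. It has degree $N$ on a general fiber of $q$. The Hodge class $x'=\eta\cdot q^*q_*x$ thus satisfies $q_*x'=Nq_*x$, and so $x'^2\equiv x^2$. An odd multiple of $x'$ lies in $A_k$.
\end{proof}

\subsection{The isometry}

\begin{proposition}\label{prop-hodge}
For every $n \geq 3$ there is a Hodge isometry $\Lambda_1\cong\Lambda_k$.
\end{proposition}

\begin{proof}
For odd $n$ this is Lemma~\ref{lemma-H}, so let $n$ be even. We use a theorem of Nikulin \cite[Corollary 1.13.3 and Theorem 1.14.2]{Nikulin}. Suppose two even indefinite lattices have the same signature, and their rank exceeds the number of generators of their discriminant groups by at least $2$. Then every isomorphism of their discriminant forms is induced by an isometry.

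Let $\Lambda^0_k\subset\Lambda_k$ be the sublattice of vectors of even square, and put $A_k^0=A_k\cap\Lambda^0_k$. The index of $\Lambda_k^0$ is at most $2$, so $\disc\Lambda_k^0$ has order at most $4$. The map $\Lambda_k\to H_k^\vee$ is surjective by unimodularity. By Lemma~\ref{lemma-A}(2), the lattice $\Lambda_k^0$ contains $H_k$ and still surjects onto $H_k^\vee$. So $\Lambda_k^0/(H_k\oplus A_k^0)$ is the graph of an embedding $(\disc H_k)(-1)\to\disc A_k^0$, and we obtain an orthogonal decomposition
\[
\disc A^0_k\cong(\disc H_k)(-1)\oplus\disc\Lambda^0_k .
\]
By Lemma~\ref{lemma-A}(1), this group has at most $\rk A_k^0-8$ generators.

Proposition~\ref{prop-deformation} gives an isometry of abstract lattices $\gamma\colon\Lambda_1\cong\Lambda_k$. In particular $A_1^0$ and $A_k^0$ have the same signature. By Nikulin's theorem, there is an isometry $\psi\colon A_1^0\cong A_k^0$ which acts as $\Theta_*$ on the first summand above and as $\gamma$ on the second. By the first condition, $\Theta_*\oplus\psi$ extends to an isometry $\Lambda_1^0\cong\Lambda_k^0$. By the second, this extension carries $\Lambda_1/\Lambda_1^0$ to $\Lambda_k/\Lambda_k^0$, and so extends to an isometry $\Lambda_1\cong\Lambda_k$. It preserves Hodge structures, since $A_1$ and $A_k$ consist of Hodge classes.
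\end{proof}

\section{Proof of Theorem~\ref{theorem-main}}\label{section-main}

Write $X=X_k$, $S=S_k$, and $F=F_k$, and let $h\colon X\to\bP^1$ be the composite of $p$ with the genus one fibration. Its generic fiber is $S_K\times_KW_K$, where $W_K$ becomes isomorphic to $W\times\operatorname{Spec}\bar K$ over $\bar K$. Every elliptic quotient of $\mathrm{Alb}(W)_{\bar K}$ is defined over $\bC$. Hence:
\begin{equation}\label{no-maps}
\text{every rational map from $W_{\bar K}$ to an elliptic curve with $j \notin \bC$ is constant.}
\end{equation}

\begin{lemma}\label{lemma-rigid}
Every rigid prime divisor $D\subset X$ is the pullback of a rigid prime divisor on $S$ or on $\cW$.
\end{lemma}

\begin{proof}
The point $w$ gives a $K$-point of $W_K$. By~\eqref{no-maps} and the seesaw principle, every line bundle on $S_K\times W_K$ is an exterior tensor product. Divisors contained in fibers of $h$ are pulled back from $\cW$. So $\cO(D)\cong p^*L_1\otimes q^*L_2$ for line bundles $L_1$ on $S$ and $L_2$ on $\cW$.

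The sheaves $f_*L_1$ and $g_*L_2$ are torsion free, and hence are vector bundles on $\cP$. Flat base change and the projection formula give
\[
\rH^0(X,\cO(D))=\rH^0(\cP,f_*L_1\otimes g_*L_2).
\]
Vector bundles on $\cP$ are sums of line bundles, because reflexive graded $\bC[s,t]$-modules are free. As the left side is one-dimensional, it comes from the tensor product of one line bundle summand of $f_*L_1$ and one of $g_*L_2$. So the equation of $D$ is the product of a section pulled back from $S$ and a section pulled back from $\cW$. That is, $D=p^*C+q^*E$ with $C$ and $E$ effective. Since $D$ is prime and rigid, one of them is zero and the other is prime and rigid.
\end{proof}

\begin{lemma}\label{lemma-infinity}
A prime divisor $D\subset X$ lies in $h^{-1}(\infty)$ if and only if it is rigid and admits a dominant rational map to $J_\infty$.
\end{lemma}

\begin{proof}
We have $h^0(X,p^*\cO(F))=h^0(S,\cO(F))=1$, so the components of $p^{-1}(F)$ are rigid. By flatness each dominates $F$, which is isogenous to $J_\infty$.

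Conversely, let $D$ be rigid and not contained in $h^{-1}(\infty)$, and let $u\colon D\dashrightarrow J_\infty$ be a rational map. We show that $u$ is constant, using Lemma~\ref{lemma-rigid} and condition (b) of \S\ref{subsection-construction}.

Suppose $D=p^*C$. Then $C$ is not a fiber, because the fibers other than $F$ move. So $C\cdot F\geq1$. Riemann--Roch gives $1=h^0(\cO(C))\geq p_a(C)+C\cdot F$, so $C\cong\bP^1$. The general fiber of $D\to C$ is $W$, on which $u$ is constant. Thus $u$ factors through $\bP^1$ and is constant.

Suppose $D=q^*E$. The fibers of $\cW$ over points other than $0$ and $\infty$ are integral and move, so $E$ either dominates $\bP^1$ or lies over $0$. A very general fiber of $D\to E$ is then a very general fiber of $J$, or is $J_0$. In neither case is it isogenous to $J_\infty$. So $u$ factors through $E$ and is constant.
\end{proof}

\begin{proposition}\label{prop-not-birational}
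If $X_k$ and $X_l$ are birational, then $k\equiv\pm l \bmod N$.
\end{proposition}

\begin{proof}
A birational map of Calabi--Yau manifolds is an isomorphism in codimension one, so it preserves rigidity of prime divisors. By Lemma~\ref{lemma-infinity} it matches the components of the fibers over $\infty$. It therefore identifies the rings of regular functions on the complements of these fibers. Both rings are $\cO(\bP^1\setminus\{\infty\})$, so the map covers an automorphism $\alpha$ of $\bP^1$ fixing $\infty$.

On generic fibers we get a birational map
\[
S_{k,K}\times W_K\dashrightarrow\alpha^*S_{l,K}\times\alpha^*W_K .
\]
By~\eqref{no-maps}, this map and its inverse descend to the first factors. So $S_{k,K}\cong\alpha^*S_{l,K}$ as curves over $K$. Passing to Jacobians shows that $\alpha$ preserves the critical values of $J$, and hence $\alpha$ is the identity by condition (a). The only automorphisms of the elliptic curve $J_K$ are $\pm1$. Therefore $k\xi=\pm l\xi$, and $\xi$ has order $N$.
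\end{proof}

Theorem~\ref{theorem-main} now follows from Propositions~\ref{prop-CY}, \ref{prop-deformation}, \ref{prop-derived}, \ref{prop-hodge}, and~\ref{prop-not-birational}. \qed

\begin{proof}[Proof of Corollary~\ref{corollary-general}]
By symmetry it is enough to treat $X_1$. By \cite[Theorem 1.1]{Morimura}, two derived equivalent Calabi--Yau manifolds have smooth projective versal deformations over a common smooth base, with derived equivalent general fibers. Apply this to $X_1$ and $X_k$. Near the base point, the base maps submersively to the Kuranishi space of $X_1$. Choose a local section through the base point which meets the open set of derived equivalent fibers. We obtain families $X_{k,b}$ over the Kuranishi space, with $X_{k,0}=X_k$ and $\Db(X_{k,b})\simeq\Db(X_{1,b})$ for general $b$.

Birational equivalence specializes in smooth projective families~\cite{KT}. So for $k\neq\pm l$, the set of $b$ for which $X_{k,b}$ and $X_{l,b}$ are birational is a countable union of closed analytic subsets. None of them contains $0$, by Proposition~\ref{prop-not-birational}.
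\end{proof}

\section{Proof of Theorem~\ref{theorem-finite}}\label{section-finite}

In this section $X$ is an arbitrary Calabi--Yau $n$-fold. We first show that its deformation class is birationally bounded.

\begin{lemma}\label{lemma-bounded}
Let $v$ be the degree of an ample line bundle on $X$. Every $Y$ deformation equivalent to $X$ is birational to a projective klt variety with trivial canonical bundle which carries an ample Weil divisor of degree $v$.
\end{lemma}

\begin{proof}
Consider the open subschemes of Hilbert schemes which parameterize Calabi--Yau manifolds embedded by complete linear systems. By the Bogomolov--Tian--Todorov theorem, Kodaira vanishing, and the vanishing of $\rH^2(\cO)$, they are smooth and map submersively to the Kuranishi space of each member. Call a connected component \emph{good} if some member has an ample line bundle of degree $v$. The relative Picard scheme is \'etale, so this then holds for all members over a dense open subset. If two components have a member in common up to isomorphism and one is good, then so is the other, as we see in the Kuranishi space of that member. The fibers of a smooth projective family over a connected base all occur in one component. Hence $Y$ occurs in a good component.

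Take a general curve through $Y$ in this component, make a finite base change, and shrink. We get a smooth projective family $\cY\to C$ over a smooth affine curve, with $\cY_0=Y$ and $K_{\cY}\sim0$, and a line bundle $\cL$ which is ample of degree $v$ on the other fibers. Choose an effective divisor $D$ in a multiple of $\cL$. For small $\varepsilon>0$ the pair $(\cY,\varepsilon D)$ is klt and of log general type over $C$, so it has a log canonical model $\cZ\to C$ by~\cite{BCHM}.

The map $\cY\dashrightarrow\cZ$ extracts no divisors and is an isomorphism over $C\setminus\{0\}$. So $\cZ_0$ is the birational transform of $Y$, and the map is an isomorphism in codimension one. The pair $(\cZ,\cZ_0)$ is then crepant birational to $(\cY,Y)$, and hence plt. Thus $\cZ_0$ is normal and klt, with trivial canonical bundle. The transform of $\cL$ is a relatively ample $\bQ$-Cartier Weil divisor. Since $\cZ_0$ is a normal Cartier divisor, $\cZ$ is smooth at the codimension one points of $\cZ_0$. So the transform restricts to an ample Weil divisor on $\cZ_0$, whose degree is $v$ by flatness.
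\end{proof}

By \cite[Corollary 1.6]{Birkar}, klt Calabi--Yau varieties of fixed dimension with an ample Weil divisor of bounded degree form a bounded family. Stratify the base and resolve. We obtain finitely many smooth projective families $\cV\to B$ over smooth varieties, whose fibers are resolutions of varieties with canonical singularities and trivial canonical bundle, such that every $Y$ in the deformation class of $X$ is birational to a fiber $V_b$.

Let $T\subset\rH^n(X,\bZ)_{\tf}$ be the smallest primitive sub-Hodge structure whose complexification contains $\rH^{n,0}(X)$. A morphism of Hodge structures which kills $\rH^{n,0}(X)$ kills $T$.

\begin{lemma}\label{lemma-embedding}
There is an integer $c>0$, depending only on $n$, with the following property. If $Y$ is as in Theorem~\ref{theorem-finite} and is birational to $V_b$, then there is an isometric embedding of Hodge structures $\iota\colon T_{\bQ}\to\rH^n_{\mathrm{prim}}(V_b,\bQ)$ such that $c\iota$ is integral.
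\end{lemma}

\begin{proof}
We first embed $T_{\bQ}$ in $\rH^n(Y,\bQ)$. Given a Hodge isometry this is immediate. Given a derived equivalence, use the transform defined by the Mukai vector of its kernel, whose denominators are bounded in terms of $n$. It takes $\rH^{n,0}(X)$ to $\rH^{n,0}(Y)$, so its components with values in degrees other than $n$ vanish on $T$. It preserves the Mukai pairing, which on $\rH^n$ is a fixed multiple of the cup product.

Now compose with the graph of a birational map $Y\dashrightarrow V_b$. This is integral. It is an isometry on the image of $T$, because the pullbacks to a common resolution agree on $\rH^{n,0}$, and hence on $T$. The image is primitive, since cup product with an ample class kills $\rH^{n,0}$.
\end{proof}

Now we can finish the proof. The map $c\iota$ is an integral Hodge class in the polarized variation $\Hom(T,\rH^n_{\mathrm{prim}})$ of weight zero, and its self-pairing is $c^2\rk T$. By \cite[Theorem 1.1]{CDK}, the integral Hodge classes of bounded self-pairing form an algebraic variety which is finite over $B$. The classes which are $c$ times an isometric embedding form a union $B'$ of its connected components. It suffices to show that the birational type of $V_b$ is constant along any smooth connected curve $C\to B'$.

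Over $C$, the image of a generator of $\rH^{n,0}(X)$ is a flat section spanning $\rH^{n,0}(V_b)$. After a finite base change, choose a semistable model $\rho\colon\bar\cV\to\bar C$ over the completed curve. The bundle $\rho_*\omega_{\bar\cV/\bar C}$ is the extension of $\rH^{n,0}$ inside Deligne's canonical extension, so the flat section trivializes it. Let $R$ be the divisor of the corresponding section of $\omega_{\bar\cV/\bar C}$. As the fibers are reduced, the support of $R$ contains no entire fiber. The general fiber has Kodaira dimension zero, so
\[
\rho_*\omega_{\bar\cV/\bar C}^{j}=\rho_*\cO(jR)=\cO_{\bar C} \qquad\text{for all } j\geq1 .
\]
When the general fiber has a good minimal model, as it does here, Kawamata's theorem \cite[Theorem 1.1]{Kawamata} gives $\kappa(\det\rho_*\omega^j_{\bar\cV/\bar C})\geq\mathrm{Var}(\rho)$ for some $j$. Hence $\mathrm{Var}(\rho)=0$, that is, the geometric generic fiber is birational to a variety defined over $\bC$. By specialization~\cite{KT}, every fiber over $C$ is birational to this variety. Since $B'$ has finitely many connected components, Theorem~\ref{theorem-finite} follows. \qed

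\appendix

\section{The toric resolution}\label{appendix}

For convenience we include a proof of Singh's result, Lemma~\ref{lemma-resolution}. The fan of $P$ consists of the cones over the proper faces of the reflexive simplex $\Delta^\vee$ with vertices $e_0,\dots,e_d$ and $-(a_0,\dots,a_d)$. A regular unimodular triangulation of $\Delta^\vee$ restricts to one of its boundary, and so gives a projective crepant resolution. The facet spanned by $e_0,\dots,e_d$ is already unimodular, so the resolution is an isomorphism over $\bA^{d+1}$.

The affine map $v\mapsto(r_iv_i-\sum_jv_j+1)_i$ carries $\Delta^\vee$ to $\Delta$, and its linear part has determinant $M(1-\sum1/r_i)=1$. So it suffices to triangulate $\Delta=\Delta_d$. We use induction on $d$, the case of the segment $\Delta_0$ being clear.

The affine function $u(m)=(r_d-1)(1-\sum_{i<d}m_i/r_i)$ is integral, and is nonnegative on $\Delta_{d-1}$. By the chimney lemma of~\cite{HPPS}, the region between the graphs of two integral affine functions has a regular unimodular triangulation whenever its base does. This applies to
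\[
Q=\{(m,m_d) \mid m\in\Delta_{d-1},\ 0\leq m_d\leq u(m)\}.
\]
The simplex $\Delta_d$ is obtained from $Q$ by attaching the pyramid over the facet $m_d=u(m)$ with apex $r_de_d$. The apex has lattice distance one from this facet. Coning therefore extends the triangulation of $Q$ to a regular unimodular triangulation of $\Delta_d$. \qed

\end{document}
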